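\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}

\title[Periodic Schr\"odinger waves]{Pointwise convergence of periodic Schr\"odinger waves below the exponent $2/7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The series
\[
u(x,t)=\sum_{n\in\Z}a_n\,e(nx+n^2t),\qquad e(y)=e^{2\pi i y},
\]
solves the free Schr\"odinger equation on the circle $\T=\R/\Z$ with datum $f=u(\cdot,0)$. A question going back to L.~Carleson \cite{Car} asks for which $s$ the condition $f\in H^s$ forces $u(x,t)\to f(x)$ almost everywhere as $t\to0$. On the real line the answer is $s\ge 1/4$ \cite{Car}, \cite{DK}. On the circle it is still unknown. A.~Moyua and L.~Vega \cite{MV} showed that $s\ge1/4$ is necessary, and they deduced from the $L^6$ estimate of J.~Bourgain \cite{Bou} that $s>1/3$ is sufficient.

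The tori of dimension $d\ge2$ have been settled recently: the exponent $d/(d+2)$ given by the Strichartz estimates \cite{CLS} is sharp \cite{GT}, \cite{CGZ}. For $d=1$ this formula gives $1/3$, which cannot be improved in the maximal estimate if the squares are replaced by a general uniformly convex sequence \cite{FRW}. Any progress must therefore use arithmetic. C.~Demeter \cite{D1} translated the question into a counting problem for a graph, and in \cite{D2} he reached $s>5/16$, the best exponent that we know of in the literature. The conjectured value is $1/4$.

\medskip

Our main result is the following maximal estimate.

\begin{theorem}\label{main}
There is an absolute constant $\kappa>0$ such that
\[
\Big\|\sup_{t\in\R}\Big|\sum_{|n|\le N}a_ne(nx+n^2t)\Big|\Big\|_{L^2(\T)}
\ll N^{2/7-\kappa}\Big(\sum_{|n|\le N}|a_n|^2\Big)^{1/2}
\]
for every $N\ge1$ and all $a_n\in\mathbb C$.
\end{theorem}

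It has the usual consequence, in which $u$ is the limit of its dyadic partial sums.

\begin{theorem}\label{conv}
If $f\in H^s(\T)$ with $s>2/7-\kappa$, then $u(x,t)\to f(x)$ as $t\to0$ for almost every $x$.
\end{theorem}

We do not reach $1/4$. The constant $\kappa$ is effective but small, and we have not computed it.

The proof has two parts. The first uses only the size of the Schr\"odinger kernel and counts configurations of rational approximations, averaging over the denominators. It stops at $2/7$, but it also describes any datum that comes close to this exponent: at each of many times, $u$ must be large on a dense subset of an arithmetic progression. The second part rules out such a datum by means of the phase of the kernel. A progression identifies the relevant frequencies with vectors in $\Z^2$. Different times can share many frequencies only when these vectors are far from primitive, whereas the phases force the primitive vectors to contribute.

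From \cite{D1} and \cite{D2} we borrow the reduction to a graph, the idea of attaching to each vertex a common divisor of its denominators, and that of counting common neighbors of times lying on one grid. Lemma~\ref{divisor} is a variant of a divisor argument in \cite{Bou}, and the use of random translates in \S6 is due to E.M.~Stein \cite{St}.

\medskip

In \S2 we study the kernel near a rational time and build the graph. The counting tools are gathered in \S3 and applied in \S4, which contains the first part of the proof. Primitive frequencies are the subject of \S5, and the argument is completed in \S6. The last section is informal and describes the critical case.

\medskip

We fix a small $\delta>0$ and take $N$ large in terms of $\delta$. We write $A\lesssim B$ for $A\le N^{C\delta}B$ with $C$ independent of $\delta$ and $N$, and $A\sim B$ for $A\lesssim B\lesssim A$. The constants in a conclusion may depend on those in the hypotheses. Each statement is applied a bounded number of times, so an inequality $N^c\lesssim1$ with an absolute $c>0$ is a contradiction once $\delta$ is small. We write $A\approx B$ for equality up to powers of $\log N$, and $\|y\|$ for the distance from $y$ to $\Z$.

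Besides the divisor bound and the large sieve \cite[Ch.~7]{IK}, we use two standard facts. For fixed $C$ and large $Y$, a multiple of a Fej\'er kernel is a nonnegative trigonometric polynomial of degree less than $Y$, with coefficients $O(1/Y)$, that is at least $1$ for $\|y\|\le C/Y$. We call it a \emph{Fej\'er majorant}. Secondly, a symmetric convex planar body of area $\mathcal A$ that contains two independent vectors of a lattice of covolume $V$ contains $O(\mathcal A/V)$ vectors of that lattice.

\section{Local analysis}

From now on $u(x,t)=\sum_{|n|\le N}a_ne(nx+n^2t)$ with $\sum|a_n|^2\le1$.

A \emph{configuration of multiplicity $w$} is a set $\Omega$ of points $(x,t)\in\T^2$ such that the coordinates $x$ are $1/N$-separated, the times $t$ are multiples of $1/(8N^2)$, and each time that occurs carries exactly $w$ points. We denote by $\TT$ the set of times, by $T$ its cardinality and by $X_t$ the set of $x$ with $(x,t)\in\Omega$. Thus $|\Omega|=wT\le N$. The configuration is \emph{critical} if $|\Omega|\gtrsim N$ and $|u|^2\gtrsim N^{4/7}$ on $\Omega$.

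Let $QH\le N$. An ordered pair of points $(x,t),(y,s)\in\Omega$ is an \emph{edge of type $(Q,H)$} if, for some irreducible fraction $a/q$,
\begin{equation}\label{edge}
Q\le q<2Q,\qquad \Big\|t-s-\frac aq\Big\|\le\frac1{QHN},\qquad \|q(x-y)\|\le\frac1H .
\end{equation}
A set $\E$ of such edges is \emph{large} if $|\E|\gtrsim N^{2+1/14}H^{-1/2}$. Since $|\E|\le N^2$, this requires $H\gtrsim N^{1/7}$, and then $a/q$ is determined modulo $1$ by $t-s$. We call $q$ the \emph{denominator} of the edge.

Edges record the large values of the kernel
\[
K(x,t)=\sum_{|n|\le N\log N}g(n)e(nx+n^2t),\qquad g(n)=e^{-\pi n^2/N^2}.
\]
The truncation only produces errors $O(N^{-100})$.

\begin{proposition}\label{graph}
Let $\Omega$ be a critical configuration. There are $Q,H,\vartheta$, unimodular numbers $c_x$ and a set $\PP\subset\TT^2$ with
\begin{equation}\label{manypairs}
\vartheta w^2|\PP|\gtrsim N^{2+1/14}H^{-1/2},
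\end{equation}
such that every $(t,s)\in\PP$ carries $\gtrsim\vartheta w^2$ edges of type $(Q,H)$ and satisfies
\begin{equation}\label{coherent}
\Big|\sum_{x\in X_t}\sum_{y\in X_s}c_x\overline{c}_yK(x-y,t-s)\Big|\ge\vartheta w^2\sqrt{NH}.
\end{equation}
\end{proposition}

We shall meet sets $X_t$ that resemble progressions. For $\xi\in\R$ we give $\Z^2$ the norm
\[
|(n,\beta)|_\xi=\max\big(|n|/N,\ w|n\xi-\beta|\big),
\]
whose unit ball has area $4N/w$, and we put
\[
S_\xi=\{h\in\Z:\ |h|\le N,\ \|h\xi\|\le1/w\}.
\]
We say that a $1/N$-separated set $X$ has \emph{step} $\xi$ if it lies within distance $\lesssim1/N$ of the union of $\lesssim1$ translates of $\{j\xi:|j|\le w\}$, and $\Z^2$ contains two independent vectors of norm $\lesssim N^{-1/7}$.

\begin{proposition}\label{major}
If $X$ has step $\xi$ and $\Phi$ is a trigonometric polynomial of degree at most $N\log N$, then
\[
\sum_{x\in X}|\Phi(x)|^2\lesssim w\sum_{h\in S_\xi}\big|\widehat{|\Phi|^2}(h)\big|.
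\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{graph}]
By Dirichlet's theorem any real $\sigma$ can be written as $a/q+\tau$ with $(a,q)=1$, $q\le N$ and $|\tau|\le1/(qN)$. Put $z=N^{-2}-2i\tau$ and $H_0=1/(qN|z|)$, so that $1\ll H_0\le N/q$ and $|\tau|\le1/(qH_0N)$. Poisson summation in each class modulo $q$ gives
\[
K(x,\sigma)=\frac1{q\sqrt z}\sum_{b\in\Z}e^{-\pi(x-b/q)^2/z}\sum_{n=1}^qe\Big(\frac{an^2+bn}q\Big)+O(N^{-100}).
\]
The Gauss sums are $O(\sqrt q)$, hence
\begin{equation}\label{kernel}
K(x,\sigma)\ll\sqrt{NH_0}\,\exp\big(-H_0^2\|qx\|^2\big)+N^{-100}.
\end{equation}

Choose $c_x$ with $c_xu(x,t)>0$ on $\Omega$, and let $\Gamma(t,s)$ be the double sum in \eqref{coherent}. By the Cauchy--Schwarz inequality,
\[
N^{2+4/7}\lesssim\sum_{|n|\le N}\Big|\sum_{(x,t)\in\Omega}c_xe(nx+n^2t)\Big|^2\ll\sum_{t,s\in\TT}\Gamma(t,s).
\]
Discard the pairs with $|\Gamma|\le1$, sort the rest by the dyadic sizes of $q$, $H_0$ and $|\Gamma|$, and let $\PP$ be the class that contributes most. Let $Q$, $H\log N$ and $\vartheta w^2\sqrt{NH}$ be the lower ends of its three ranges. This gives \eqref{manypairs} and \eqref{coherent}. By \eqref{kernel} each edge contributes $\lesssim\sqrt{NH}$ to $\Gamma(t,s)$ and the other terms are negligible, so there are $\gtrsim\vartheta w^2$ edges.
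\end{proof}

\begin{proof}[Proof of Proposition~\ref{major}]
Reproducing $\Phi$ with a smooth kernel, we have
\[
|\Phi(x)|^2\lesssim N\int_{\|y-x\|\le N^{\delta-1}}|\Phi(y)|^2\,dy+N^{-10}\|\Phi\|_2^2 .
\]
The sum of the last terms is absorbed by $h=0$. The arcs of integration overlap $\lesssim1$ times and are covered by $\lesssim1$ translates of $U=\{j\xi+y:|j|\le w,\ |y|\le1/N\}$. Take a Schwartz function $W\ge\mathbf 1_{[-1,1]}$ with $\widehat W$ supported in $[-1,1]$. The function
\[
\sum_{j,l\in\Z}W(j/w)\,W\big(N(y-j\xi+l)\big)
\]
majorizes $\mathbf 1_U$. By Poisson summation its Fourier coefficients are $O(w/N)$ and vanish outside $S_\xi$. Integrating its translates against $|\Phi|^2$ proves the result.
\end{proof}

\section{Arithmetic lemmata}

The first lemma limits the number of rational relations among times.

\begin{lemma}\label{divisor}
Let $Y\ge N$, $QY\ll N^2$ and $\eta=Q/(d_0Y)$, where $1\le d_0\le 2Q$. For each integer $d\in[d_0,2d_0)$ let $\mathcal U_d\subset\T$ be $\gg d/(QY)$-separated, and suppose that $U=\sum_d|\mathcal U_d|\le N$. Then the number of $(d,\tau,s,m)$ with $\tau\in\mathcal U_d$, $s\in\TT$, $1\le m\le2Q/d$ and $\|m(\tau-ds)\|\ll1/Y$ is $\lesssim N\sqrt{\eta UT}$. In particular,
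\begin{equation}\label{plain}
\sum_{t,s\in\TT}\#\{|h|\le2N:\ \|2h(t-s)\|\le1/N\}\lesssim NT.
\end{equation}
\end{lemma}

\begin{proof}
A Fej\'er majorant bounds the number by a constant times
\[
\frac1Y\sum_{|j|<Y}\sum_{d,m}\Big|\sum_{\tau\in\mathcal U_d}e(jm\tau)\Big|\,\Big|\sum_{s\in\TT}e(jmds)\Big|.
\]
The terms with $j=0$ give $O(\eta UT)$, which is admissible. For the others we use the Cauchy--Schwarz inequality, the divisor bound for $jm$ and $jmd$, and the large sieve. They give $\lesssim Y^{-1}(QYU/d_0)^{1/2}(N^2T)^{1/2}$. For \eqref{plain} take $d_0=1$, $\mathcal U_1=\TT$, $Q=2N$ and $Y=N$.
\end{proof}

In the rest of the section $m\ll N$ is a modulus, $\langle c\rangle$ is a residue of $c$ of least absolute value, and $\M$ is a set of integers $m_1\in[m/2,2m]$ with $(m_1,m)\le N^\delta$. All parameters lie between fixed powers of $N$, and $D\ge1$. A \emph{list} $B$ is a nonempty finite family of residues, possibly repeated, and $\widehat B(c)=\sum_{\beta\in B}e(c\beta/m)$. We say that $\M$ is \emph{$(D,\eta_0)$-controlled} if there is a list $B$ such that each $m_1\in\M$ satisfies $0<|\langle m_1\beta\rangle|\le\eta_0m$ for $\gtrsim|B|/D$ members $\beta$ of $B$.

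\begin{lemma}\label{bilinear}
Let $\M$ be $(D,\eta_0)$-controlled, let $\M'$ be any set of integers in $[m/2,2m]$, and let $(a,m)=1$ and $\eta\le N^{-\delta}$. The number of $(m_1,m')\in\M\times\M'$ with $\|am_1m'/m\|\ll\eta$ is
\[
\lesssim\eta|\M||\M'|+\big(Dm(\eta+\eta_0)|\M||\M'|\big)^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{size}
Let $B$ be a list in which each residue occurs $O(\mu)$ times. Suppose that $|B|\lesssim Db$ and $H\ge N^{1/10}D$.
\begin{enumerate}
\item[(i)] If each $m_1\in\M$ satisfies $0<|\langle m_1\beta\rangle|\ll m/H$ for at least $b$ members of $B$, then $|\M|\lesssim D^2m\mu/(Hb)$.
\item[(ii)] Fix an integer $m_2$. Suppose that for each $m_1\in\M$ there is a sublist with at least $b$ members for which the vectors $(\langle m_1\beta\rangle,\langle m_2\beta\rangle)$ are $O(m/H)$, and every line through the origin contains fewer than half of them. Then $|\M|\lesssim D^4m\mu/(H^2b)$.
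\end{enumerate}
\end{lemma}

For the proofs we need a bound for a multiplicative energy.

\begin{lemma}\label{energy}
Let $\M$ be $(D,\eta_0)$-controlled and let $r(c)$ be the number of $(j,m_1)$ with $1\le j\le Y$, $m_1\in\M$ and $jm_1\equiv c\pmod m$. Then
\[
\sum_{c\bmod m}r(c)^2\lesssim DY(1+Y\eta_0)|\M|.
\]
\end{lemma}

\begin{proof}
Fix $c$ and $\beta$, and consider the representations for which $y=\langle m_1\beta\rangle$ satisfies $0<|y|\le\eta_0m$. The nonzero integer $jy$ is congruent to $c\beta$, so it takes $O(1+Y\eta_0)$ values, and $j$ divides one of them. Each $j$ leaves $O((c,m))$ choices for $m_1$. Averaging over the list, $r(c)\lesssim D(1+Y\eta_0)(c,m)$. Now write $\sum r(c)^2=\sum_{j,m_1}r(jm_1)$ and use $(jm_1,m)\le N^\delta(j,m)$ and $\sum_{j\le Y}(j,m)\lesssim Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bilinear}]
With $Y=1/\eta$, a Fej\'er majorant gives the bound
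\[
\ll\eta|\M||\M'|+\eta\sum_{c\bmod m}r(c)\Big|\sum_{m'\in\M'}e(acm'/m)\Big|.
\]
Apply the Cauchy--Schwarz inequality, Parseval's identity and Lemma~\ref{energy}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{size}]
By Parseval's identity,
\begin{equation}\label{pars}
\sum_{c\bmod m}|\widehat B(c)|^2\ll m\mu|B|\lesssim Dm\mu b.
\end{equation}

(i) A Fej\'er majorant gives $\sum_{|k|<H}|\widehat B(km_1)|\gg Hb$ for each $m_1\in\M$, and the term $k=0$ is negligible. The set $\M$ is $(D,O(1/H))$-controlled. Summing over $m_1$ and using Lemma~\ref{energy} and \eqref{pars}, we get $(Hb|\M|)^2\lesssim DH|\M|\cdot Dm\mu b$.

(ii) For each $m_1$, at least $b^2/4$ pairs $(\beta,\beta')$ from its sublist make the vectors
\[
\mathbf y_1=(\langle m_1\beta\rangle,\langle m_1\beta'\rangle),\qquad
\mathbf y_2=(\langle m_2\beta\rangle,\langle m_2\beta'\rangle)
\]
independent. Hence one pair serves a set $\M_0\subset\M$ with $|\M_0|\gtrsim D^{-2}|\M|$. We fix this pair and a nonzero coordinate $y$ of $\mathbf y_2$. A product of two Fej\'er majorants gives
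\begin{equation}\label{two}
\sum_{|k|,|l|<H}|\widehat B(km_1+lm_2)|\gg H^2b\qquad(m_1\in\M_0).
\end{equation}
By the trivial bound $|\widehat B|\lesssim Db$, we may omit the terms with $k=0$ or $(k,m)>N^{C\delta}D$ if $C$ is a large constant.

Consider the remaining triples $(k,l,m_1)$ with $km_1+lm_2\equiv c$ for a given $c$. The vector $\mathbf z=k\mathbf y_1+l\mathbf y_2$ is $O(m)$ and congruent to $(c\beta,c\beta')$, so it takes $O(1)$ values. Since $\det(\mathbf z,\mathbf y_2)=k\det(\mathbf y_1,\mathbf y_2)\ne0$, there are $\lesssim1$ choices for $k$. Given $\mathbf z$ and $k$, we know $ly$ modulo $k$, which leaves $O(\phi(k))$ choices for $l$, where $\phi(k)=H(k,y)/|k|$. Finally there are $O((k,m))\lesssim D$ choices for $m_1$. Thus the sum of $1/\phi(k)$ over these triples is $\lesssim D$, while $\sum_{0<|k|<H}\phi(k)\lesssim H$. Summing \eqref{two} over $\M_0$ and applying the Cauchy--Schwarz inequality with weights $\phi(k)$ and \eqref{pars}, we obtain
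\[
(H^2b|\M_0|)^2\lesssim H^2|\M_0|\cdot D^2m\mu b,
\]
which proves the claim.
\end{proof}

\section{Averages over the denominators}

We now show that a large set of edges exists only in a very special situation. The function $u$ plays no role in this section.

\begin{proposition}\label{structure}
Let $\E$ be a large set of edges of type $(Q,H)$ in a configuration of multiplicity $w$, regarded as a bipartite graph between two copies of $\Omega$. Then the following hold.
\begin{enumerate}
\item[(a)] $H\sim N^{1/7}$, $Q\sim H^6$ and $w\gtrsim H$.
\item[(b)] On each side there is a vertex with a set of $\gtrsim H^5/w$ denominators such that any integer dividing half of them is $\lesssim1$.
\item[(c)] For some edge, with fraction $a/q$, there are $\gtrsim N/w$ pairs $(q_1,q')$ such that $q_1$ is a denominator at one end, $q'$ is a denominator at the other, and $\|aq_1q'/q\|\lesssim H^{-2}$.
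\item[(d)] For $\gtrsim N/w$ times $t$, some subset of $X_t$ with $\gtrsim w$ elements has a step.
\end{enumerate}
\end{proposition}

We state separately a familiar pigeonholing device.

\begin{lemma}\label{uniform}
Given $r=O(1)$ partitions of a set with $E\le N^2$ elements, there is a subset with $\approx E$ elements in which the nonempty cells of each partition have the same size up to powers of $\log N$.
\end{lemma}

\begin{proof}
There are $s_1,\dots,s_r$ such that $E'\approx E$ elements lie, for each $i$, in a cell of the $i$th partition of size in $[s_i,2s_i)$. These elements meet at most $E/s_i$ such cells. Starting from them, delete repeatedly any cell with fewer than $s_iE'/(2rE)$ remaining elements. At most $E'/2$ elements are lost.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
Put $\rho=1/(QHN)$. We use the letters $v$ and $p$ for the vertices of the first and second sides.

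\smallskip
\emph{Step 1: preparing the graph.} In any subgraph let $d(\cdot)$ be the greatest common divisor of the denominators at a vertex. Choose the subgraph that maximizes the sum of $(d(v)d(p))^\delta$ over its edges, and keep its function $d$ from now on. For each $d$ divide $\T$ into equal arcs of length comparable to $d\rho$. Two vertices on the same side belong to the same \emph{atom} if they have the same $d$ and their values of $dt$ lie in the same arc.

By dyadic pigeonholing and Lemma~\ref{uniform}, we pass to a subgraph that retains the maximal sum up to powers of $\log N$ and has the following properties. On each side $d$ is constant up to a factor $2$. The partitions of the edges according to $v$, to $(v,q)$, to the atom of $v$, and to the pair formed by this atom and $p$ are uniform in the sense of the lemma, and so are the four symmetric ones. We call this subgraph $\E$ again and write $|\E|=N^2/D$. It is still large, that is,
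\begin{equation}\label{HD}
H\gtrsim N^{1/7}D^2,\qquad D\ge1 .
\end{equation}
We ignore isolated vertices. A vertex on side $i$ has degree $\approx\Delta_i$, where $\Delta_i\ge N/D$, and $\approx L_i$ different denominators.

Call a vertex \emph{regular} if, for every integer $e>N^\delta$, the number $de$ divides the denominators of at most a proportion $N^{-\delta^2/2}$ of its edges. On either side the irregular vertices carry a proportion at most $N^{-\delta^2/3}$ of the edges. Otherwise, keeping at each of them only the edges with $de\mid q$ for an offending $e$, we would exceed the maximal sum. By the divisor bound, if $q$ is a denominator at a regular vertex, then all but a proportion $N^{-\delta^2/3}$ of its edges have a denominator $q_1$ with $(q,q_1)\le dN^\delta$.

We label the sides so that
\begin{equation}\label{label}
L_2\lesssim L_1 .
\end{equation}
Suppose that $d_0\le d(v)<2d_0$ on the first side, and put
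\[
\mu=\frac{d_0N}{QH}\ge1,\qquad \eta=\frac1{H^2\mu}.
\]
Every denominator at $v$ has the form $q=dm$ with $m\asymp N/(H\mu)$.

\smallskip
\emph{Step 2: atoms.} On the first side each atom has $\approx A$ vertices, and a vertex $p$ adjacent to it has $\approx b_1$ neighbors in it. Thus an atom is adjacent to $\approx A\Delta_1/b_1$ vertices, and $A\lesssim Db_1$. An atom involves $O(\mu)$ times, so $A\lesssim\mu w$.

If an atom, whose arc has center $\tau$, is joined to a vertex with time $s$, then $\|m(\tau-ds)\|\ll1/(HN)$. By Lemma~\ref{divisor} with $Y=HN$, the number of pairs formed by an atom and such a time is $\lesssim N^2(\eta/Aw)^{1/2}$. Each carries $\lesssim wb_1$ edges, so
\begin{equation}\label{hoff}
wb_1^2/A\gtrsim\mu H^2/D^2 .
\end{equation}

Two vertices of an atom that are adjacent to the same $p$ use the same denominator. Indeed, $\|a/m-a'/m'\|\ll d\rho$, and $d\rho mm'\ll\eta$ is small.

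Take a vertex $v=(x,t)$ and three neighbors $p_0,p_1,p_2$, with denominators $q=dm$, $q_1=dm_1$ and $q_2=dm_2$. Let $B_0$, $B_{01}$, $B_{02}$ and $B_{012}$ be the sets of vertices in the atom of $v$ that are adjacent to all the $p_i$ with the indicated indices. For $(x',t')\in B_0$ we have
\begin{equation}\label{beta}
q(x'-x)=\beta+O(1/H)\qquad\text{with }\beta\in\Z.
\end{equation}
This turns $B_0$ into a list modulo $m$. Each residue occurs $O(\mu)$ times, by the separation of the $x'$. Multiplying \eqref{beta} by $m_i/m$ we get
\begin{equation}\label{small}
\langle m_i\beta\rangle\ll m/H\qquad\text{on }B_{0i}\quad(i=1,2).
\end{equation}

\smallskip
\emph{Step 3: good triples.} All but a proportion $o(1)$ of the quadruples $(v,p_0,p_1,p_2)$ satisfy $(m_1,m)\le N^\delta$, $(m_2,m)\le N^\delta$ and
\begin{equation}\label{inter}
|B_{01}|\ge N^{-\delta}\max\Big(\frac{b_1^2}A,\frac w{D^2}\Big),\qquad
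|B_{012}|\ge\frac{\max(|B_{01}|,|B_{02}|)}{N^{\delta}D}.
\end{equation}
The conditions on the common divisors come from Step~1. For \eqref{inter}, note first that each atom accounts for $\approx A\Delta_1^2$ triples $(v,p_0,p_1)$ and, up to logarithms, for at most $(A\Delta_1/b_1)^2$ pairs $(p_0,p_1)$. So few triples have $|B_{01}|<N^{-\delta}b_1^2/A$. Next, there are at least $N^3/D^2$ triples, and $B_{01}$ is determined by $(t,d,p_0,p_1)$. These data take at most $N^{3+o(1)}/w$ values because $d\mid q$. So few triples have $|B_{01}|<N^{-\delta}w/D^2$. Finally, $p_2$ takes at most $N$ values, so the quadruples with $|B_{012}|<N^{-\delta}|B_{01}|/D$ number at most $N^{1-\delta}/D\le N^{-\delta}\Delta_1$ times the number of triples. The same holds for $B_{02}$.

Call a quadruple \emph{flat} if some line through the origin contains the vector $(\langle m_1\beta\rangle,\langle m_2\beta\rangle)$ for at least half of $B_{012}$. We retain a proportion $\approx1$ of the quadruples so that they satisfy the above conditions, have $b\le|B_{01}|<2b$ for a fixed $b$, and are either all flat or all non-flat. For each edge $(v,p_0)$ we fix the $p_2$ that occurs most often, and we call $(v,p_0,p_1)$ \emph{good} if it forms a retained quadruple with this $p_2$. There are $\approx|\E|\Delta_1$ good triples.

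Let $\M(v,p_0)$ be the set of $m_1$ that arise from good triples. For a proportion $\approx1$ of the edges it has $\approx L_1$ elements. By \eqref{hoff} and \eqref{inter},
\begin{equation}\label{bs}
|B_0|\lesssim Db,\qquad b\gtrsim\frac w{D^2},\qquad wb\gtrsim\frac{\mu H^2}{D^2},\qquad b\gtrsim\frac{\sqrt\mu\,H}{D^2}.
\end{equation}
Each value of $\langle m_i\beta\rangle$ is taken $O(N^\delta\mu)$ times on $B_0$. So if $b\ge N^{2\delta}\mu$, we can apply Lemma~\ref{size}(i) to $B_0$ and get
\begin{equation}\label{L}
L_1\lesssim\frac{D^2N}{H^2b}.
\end{equation}
Otherwise we use $L_1\lesssim m$. In both cases $L_1\lesssim N/(Hb)$.

\smallskip
\emph{Step 4: quadrilaterals.} The data $(p_0,p_1,q_1,d)$ of a good triple take $\lesssim N|\E|L_2/\Delta_2$ values. By the Cauchy--Schwarz inequality there are
\begin{equation}\label{quad}
\gtrsim|\E|\Delta_1^2\Delta_2/(NL_2)
\end{equation}
pairs of good triples $(v,p_0,p_1)$, $(v',p_0,p_1)$ with the same data. Let $a/q$ and $a'/q'$, with $q'=dm'$, be the fractions of the edges $(v,p_0)$ and $(v',p_0)$. The times of $v$ and $v'$ differ by a multiple of $1/q_1$ up to $O(\rho)$, hence so do $a/q$ and $a'/q'$. Multiplying by $dm_1m'$,
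\begin{equation}\label{tri}
\|am_1m'/m\|\ll\eta .
\end{equation}

Let $R$ be the largest number of pairs $(m_1,m')$ that arise in this way from one edge $(v,p_0)$. Given the edge and the pair, there are $\lesssim\Delta_1/L_1$ choices for $p_1$. The difference of two possible times for $v'$ is then within $O(\rho)$ of a multiple of $1/q_1$ and of a multiple of $1/q'$. These two multiples coincide, since $\rho Q^2$ is small. As $(m_1,m')\le N^\delta$, the vertex $v'$ lies in one of $\lesssim1$ atoms, each of which offers at most $2b$ choices. Comparing with \eqref{quad},
\begin{equation}\label{R}
R\gtrsim\frac{NL_1}{D^2bL_2}.
\end{equation}
If all the sets $\M(v,p_0)$ are $(D,\eta_0)$-controlled, then \eqref{label}, \eqref{tri}, \eqref{R} and Lemma~\ref{bilinear} give
\begin{equation}\label{key}
\frac N{D^2b}\lesssim\eta L_2^2+L_2\Big(\frac{DN(\eta+\eta_0)}{H\mu}\Big)^{1/2}.
\end{equation}

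\smallskip
\emph{Step 5: two impossible cases.} Suppose first that $b\le N^{3\delta}D\mu$. Then \eqref{bs} gives in turn $w\gtrsim H^2/D^3$, $b\gtrsim H^2/D^5$ and $\mu\gtrsim H^2/D^6$. In \eqref{tri} there are $\lesssim L_1$ pairs with $m\mid m_1m'$. For the others the product $m_1m'$ takes $O(\eta m^2)$ values. Hence
\[
\frac N{D^2b}\lesssim R\lesssim\frac N{Hb}+\frac{N^2}{H^4\mu^3}.
\]
The first term on the right is negligible by \eqref{HD}. We obtain $N\gtrsim H^4\mu^2/D^3\gtrsim H^8/D^{15}\gtrsim N^{8/7}$, a contradiction. So $b>N^{3\delta}D\mu$, and \eqref{L} holds.

Suppose next that the retained quadruples are non-flat. Lemma~\ref{size}(ii), applied to $B_{02}$ with the sublists $B_{012}$, gives $L_1\lesssim D^5N/(H^3b)$ by \eqref{small} and \eqref{inter}. The same list shows that $\M(v,p_0)$ is $(D,O(1/H))$-controlled. Now \eqref{key} yields $N\gtrsim H^8b\mu/D^{12}$ or $N\gtrsim H^8\mu/D^{15}$, and both contradict \eqref{HD}.

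\smallskip
\emph{Step 6: the flat case.} Fix $(v,p_0)$, and with it $p_2$. For a good $p_1$ let $B^*$ be the part of $B_{012}$ whose vectors lie on the line. It has at least $N^{2\delta}\mu/2$ elements, so the line is not an axis and most of these vectors are nonzero. We can write
\[
(\langle m_1\beta\rangle,\langle m_2\beta\rangle)=j(\beta)\,(y_1,y_2)\qquad(\beta\in B^*),
\]
where $y_1,y_2$ are nonzero integers and the integers $j(\beta)$ have no common factor. An integer combination $\beta_0$ of the $\beta$ then satisfies $m_i\beta_0\equiv y_i\pmod m$ for $i=1,2$. Since $j$ takes $\gtrsim b/(D\mu)$ values, \eqref{small} gives $|y_1|\lesssim mD\mu/(Hb)$. The integer $y_2$ divides $\gtrsim|B_{02}|/D$ of the nonzero numbers $\langle m_2\beta\rangle$ with $\beta\in B_{02}$. By the divisor bound it takes $\lesssim D$ values as $p_1$ varies, and so does $\beta_0$ modulo $m$.

The list of these $\beta_0$ shows that $\M(v,p_0)$ is $(D,\eta_0)$-controlled with $\eta_0\lesssim D\mu/(Hb)$. Write $L_2=D^2N/(H^2b\Theta)$, so that $\Theta\gtrsim1$ by \eqref{label} and \eqref{L}. Then \eqref{key}, \eqref{bs} and \eqref{HD} give
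\[
N\gtrsim\Theta^2\min\Big(\frac{H^6b\mu}{D^6},\frac{H^7\mu^2}{D^9},\frac{H^6b}{D^{10}}\Big)
\gtrsim\Theta^2\sqrt\mu\,\frac{H^7}{D^{12}}\gtrsim\Theta^2\sqrt\mu\,D^2N.
\]
Therefore $\Theta$, $\mu$ and $D$ are $\sim1$, and $H^7\sim N$. It follows that $d_0\sim1$, $QH\sim N$, $w\sim b\gtrsim H$ and $L_1\sim L_2\sim H^5/w$. This proves (a). Any regular vertex gives (b) for the first side. Since $L_1\sim L_2$, condition \eqref{label} also holds with the sides exchanged, and (b) follows for the second side. Part (c) comes from \eqref{tri} and \eqref{R}.

For (d), take an edge with $|\M(v,p_0)|\gtrsim L_1\sim m/(Hw)$. Given $\beta_0$, only $O(y)$ values of $m_1$ can have $0<|y_1|\le y$. Hence $|y_1|\gtrsim m/(Hw)$ for some good $p_1$, and then $|j(\beta)|\lesssim w$ on $B^*$. We also have $m_2(\beta-j(\beta)\beta_0)\equiv0\pmod m$. By \eqref{beta}, the first coordinates of the vertices in $B^*$ lie within $\lesssim1/N$ of $\lesssim1$ translates of $\{j\xi:|j|\le w\}$, where $\xi=\beta_0/q$. Moreover $q\xi\equiv0$ and $q_1\xi\equiv y_1/m\pmod1$, which gives two independent vectors of norm $\lesssim1/H$. Thus $\xi$ is a step.

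An atom involves $\lesssim1$ times, so $\gtrsim w$ points of $B^*$ have the same time. The construction is available for $\gtrsim N$ vertices $v$, hence in $\gtrsim N/w$ atoms. Atoms are disjoint, so each time is obtained from $\lesssim1$ of them.
\end{proof}

\section{Primitive frequencies}

In this section $|\Omega|\gtrsim N$, $w\gtrsim H\sim N^{1/7}$, and each $X_t$ has a step $\xi_t$. We abbreviate $S_{\xi_t}$ to $S_t$. Given $t$, we attach to an integer $h$ the vector $\mathbf h=(h,\beta)$, where $\beta$ is the integer nearest to $h\xi_t$. The \emph{content} of $h$ at $t$ is the greatest common divisor of $h$ and $\beta$, taken to be infinite for $h=0$. Let $S_t(G)$ be the set of elements of $S_t$ with content at most $G$.

The two lemmas below say that a large content is rare, and that frequencies of small content are seldom shared by two times.

\begin{lemma}\label{content}
Let $t\in\TT$, $r>0$ and $G\ge1$. The nonzero vectors of $\Z^2$ with norm at most $r$ and content greater than $G$ consist of $\lesssim rH^6/w$ multiples of a vector depending only on $t$, and $O(r^2N/(wG))$ others.
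\end{lemma}

\begin{proof}
The successive minima satisfy $\lambda_1\lambda_2\asymp w/N$ and $\lambda_2\lesssim1/H$. A shortest vector therefore has at most $2r/\lambda_1\lesssim rH^6/w$ nonzero multiples in the ball. The number of vectors of norm at most $r/k$ off its line is $O(r^2N/(wk^2))$. Sum over $k>G$.
\end{proof}

\begin{lemma}\label{primitive}
For $G\ge1$, the number of triples $(t,t',h)$ with $t,t'\in\TT$, $h\in S_t(G)$ and $\|2h(t-t')\|\le1/(4N)$ is $\lesssim GT^2$.
\end{lemma}

\begin{proof}
Fix $t$ and $t'$. Any two integer solutions $(h,l)$ of $|h|\le N$, $|2h(t-t')-l|\le1/(4N)$ have zero determinant. So the admissible $h$ are the numbers $kq_1$ with $|k|\le H_1$, for some integers $q_1\ge1$ and $H_1\ge0$. Those in $S_t$ give vectors of the lattice $q_1\Z\times\Z$ in a symmetric parallelogram of area $4H_1q_1/w$. If these vectors span the plane, there are $O(H_1/w)$ of them. If not, at most $2G$ of them have content at most $G$. By \eqref{plain} the sum of $H_1$ over $t$ and $t'$ is $\lesssim NT$, and $N/w\lesssim T$.
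\end{proof}

\section{Proof of the main theorem}

Everything reduces to the following statement.

\begin{proposition}\label{none}
If $\delta$ is small enough and $N$ is large, there is no critical configuration.
\end{proposition}

\begin{proof}
Suppose that there is one. Proposition~\ref{graph} gives a large set of edges. By Proposition~\ref{structure}(d), after discarding points we have a critical configuration in which every $X_t$ has a step $\xi_t$. We apply Proposition~\ref{graph} to this new configuration. By Proposition~\ref{structure}(a),
\[
N\sim H^7,\qquad Q\sim H^6,\qquad w\gtrsim H,\qquad T\sim H^7/w.
\]
Since $\vartheta\lesssim1$, \eqref{manypairs} implies $\vartheta\sim1$ and $|\PP|\gtrsim T^2$.

Let $(t,s)\in\PP$ have denominator $q$. Some point of $X_s$ has $\gtrsim w$ neighbors in $X_t$. Taking differences, we find $\gtrsim w$ integer points $(j,l)$ with $|j|\lesssim w$ and $|jq\xi_t-l|\lesssim1/H$. This region has area $\lesssim w/H$, so the points are multiples of one vector. Thus $\|kq\xi_t\|\lesssim1/(Hw)$ for some $1\le k\lesssim1$, and the same holds for $\xi_s$. Keeping $\gtrsim T^2$ pairs, we may assume that one $k$ serves both ends of all of them. The numbers $k\xi_t$ are steps too, so after renaming them we have
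\begin{equation}\label{bohr}
\|q\xi_t\|,\ \|q\xi_s\|\lesssim\frac1{Hw}\qquad\text{for all }(t,s)\in\PP.
\end{equation}
In other words, the vector of $q$ has norm $\lesssim1/H$ at both ends.

By Lemma~\ref{content}, the denominators of content greater than $H^{1/8}$ at $t$ are multiples of one integer $\gtrsim Qw/H^5\sim Hw$, with $\lesssim H^{5-1/8}/w$ exceptions. By Proposition~\ref{structure}(b), the pairs whose content at the first end exceeds $H^{1/8}$ cannot make up a third of $\PP$. The same is true of the second end. So we may also assume that
\begin{equation}\label{proper}
q\text{ has content at most }H^{1/8}\text{ at }t\text{ and at }s,\qquad\text{for all }(t,s)\in\PP.
\end{equation}
We distinguish three ranges of $w$.

\smallskip
\emph{The range $w\le H^{3/2}$.} Fix $(t,s)\in\PP$, put $\sigma=t-s$, and let
\[
\Phi(x)=\sum_{y\in X_s}\overline c_yK(x-y,\sigma).
\]
By \eqref{coherent}, $\sum_{x\in X_t}|\Phi(x)|^2\gtrsim w^3NH$. Up to a negligible error,
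\[
\big|\widehat{|\Phi|^2}(h)\big|\le\sum_{y,y'\in X_s}\Big|\sum_{n\in\Z}g(n+h)g(n)e\big(n(2h\sigma-y+y')\big)\Big|.
\]
The inner sum is $O(N)$, and it is negligible unless
\begin{equation}\label{res}
\|2h\sigma-y+y'\|\le(\log N)/N .
\end{equation}
By Proposition~\ref{major}, \eqref{res} has $\gtrsim w^2H$ solutions with $h\in S_t$ and $y,y'\in X_s$.

We claim that most of them have $h\in S_t(G)$, where $G=H^{1/4}$. Fix $y$ and $y'$. By \eqref{edge}, any two solutions $h,h'$ satisfy $\|2(h-h')a/q\|\lesssim1/N$, so $q\mid2(h-h')$. By \eqref{bohr}, the vectors of the solutions lie in at most two progressions $\mathbf h_0+i\mathbf q$ with $|i|\lesssim H$. Let $k_0\le H^{1/8}$ be the content of $q$ at $t$.

If $\det(\mathbf h_0,\mathbf q)\ne0$, the content $k$ of a term divides this determinant, and it determines $i$ modulo $k/(k,k_0)$. So only $\lesssim Hk_0/G\le H^{7/8}$ terms have content greater than $G$. If $\det(\mathbf h_0,\mathbf q)=0$, then $h$ is a multiple of $q/k_0$, and $y-y'$ is within $\lesssim1/N$ of a multiple of $1/k_0$. This happens for $\lesssim wk_0$ pairs $(y,y')$. The two cases account for $\lesssim w^2H^{7/8}+wH^{9/8}$ solutions, and the claim follows because $w\gtrsim H$.

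Summing over $\PP$, there are $\gtrsim T^2w^2H$ choices of $(h,t,s,y,y')$ with $h\in S_t(G)$ for which $2ht$ is within $(\log N)/N$ of $2hs+y-y'$. Divide $\T$ into arcs $I$ of length $1/(4N)$. For $|h|\le N$ put
\begin{align*}
\nu_1(h,I)&=\#\{t\in\TT:\ h\in S_t(G),\ 2ht\in I\},\\
\nu_2(h,I)&=\#\{(s,y,y'):\ y,y'\in X_s,\ 2hs+y-y'\in I\}.
\end{align*}
By the Cauchy--Schwarz inequality, $T^2w^2H\lesssim\|\nu_1\|_2\|\nu_2\|_2$. Lemma~\ref{primitive} gives $\|\nu_1\|_2^2\lesssim GT^2$. In $\|\nu_2\|_2^2$, once two times $s,s'$ and the four points are fixed, the difference $h$ of any two admissible frequencies satisfies $\|2h(s-s')\|\le1/N$. So \eqref{plain} gives $\|\nu_2\|_2^2\lesssim w^4NT$. We conclude that $H^2\lesssim GN/T\sim Gw\le H^{7/4}$, a contradiction.

\smallskip
\emph{The range $H^{3/2}\le w\le H^{5/2}$.} Apply Proposition~\ref{structure}(c) to the edges carried by $\PP$. Let $(q,\beta)$ and $(q,\beta')$ be the vectors of $q$ at the two ends of the resulting edge. For each of the $\gtrsim H^7/w$ pairs $(q_1,q')$, let $y$ and $y'$ be the least absolute residues of $q_1\beta$ and $q'\beta'$ modulo $q$. By \eqref{bohr} they are $\lesssim H^5/w$, and by \eqref{proper} each $(y,y')$ comes from $O(H^{1/4})$ pairs.

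The residue of $q_1q'$ modulo $q$ takes $\lesssim H^4$ values, hence so does that of $yy'$. Each residue corresponds to $\lesssim1+H^4/w^2$ values of the integer $yy'$. Using the divisor bound and treating $yy'=0$ separately, we get
\[
\frac{H^7}w\lesssim H^{1/4}\Big(H^4+\frac{H^8}{w^2}+\frac{H^5}w\Big)\ll\frac{H^{7-1/4}}w,
\]
again a contradiction.

\smallskip
\emph{The range $w\ge H^{5/2}$.} Put $f_h(\theta)=\sum_na_{n+h}\overline a_ne(n\theta)$, so that $|f_h|\le1$ and $\sum_h\|f_h\|_2^2\le1$. The $h$th Fourier coefficient of $|u(\cdot,t)|^2$ has modulus $|f_h(2ht)|$. As $|u|^2\gtrsim H^4$ on $\Omega$, Proposition~\ref{major} gives
\[
\sum_{t\in\TT}\sum_{h\in S_t}|f_h(2ht)|\gtrsim TH^4 .
\]
Take now $G=H^{3/4}$. By Lemma~\ref{content}, the terms with $h\notin S_t(G)$ contribute $\lesssim T(1+H^7/(wG))\ll TH^{15/4}$. With $\nu_1$ defined as before, the large sieve and Lemma~\ref{primitive} bound the other terms by
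\[
\sum_{h,I}\nu_1(h,I)\sup_I|f_h|\ll\|\nu_1\|_2\sqrt N\lesssim T\sqrt{GN}\sim TH^{31/8}.
\]
This last contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Ma(x)=\sup_t|u(x,t)|$, with $\|a\|_2\le1$. We first show that, for $\delta$ small and $N$ large,
\begin{equation}\label{half}
\big|\{x:\ Ma(x)>N^{2/7-\delta}\}\big|<1/8 .
\end{equation}
Otherwise this set contains $\gg N$ points that are $1/N$-separated. By Bernstein's inequality in $t$, at each of them $|u|\ge\frac12N^{2/7-\delta}$ for some multiple $t$ of $1/(8N^2)$. Sorting the times by the dyadic size of the number of points that they carry, and discarding points, we obtain a critical configuration. This contradicts Proposition~\ref{none}.

Now suppose that $\{Ma>\lambda\}$ has measure $\gamma>0$, and let $J=\lceil1/\gamma\rceil$. Put $b_n=a_n\sum_{j\le J}\pm e(ny_j)$, with independent random signs and independent uniform $y_j\in\T$. Given $x$, with probability at least $1/2$ some $x+y_j$ lies in that set. In that event $Mb(x)>\lambda$ for at least half of the choices of signs. Moreover $\|b\|_2^2$ has mean at most $J$. Hence the mean of $|\{Mb>\lambda\}|-\|b\|_2^2/(8J)$ is at least $1/8$, and for some choice $|\{Mb>\lambda\}|\ge1/8$ and $\|b\|_2^2\le8J$. By \eqref{half}, $\lambda\le\sqrt{8J}\,N^{2/7-\delta}$, so that
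\[
|\{Ma>\lambda\}|\le16\,N^{4/7-2\delta}\lambda^{-2}.
\]
Since $Ma\le\sqrt{2N+1}$, integration in $\lambda$ proves the theorem with $\kappa=\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}]
Apply Theorem~\ref{main} to each dyadic block of $u$. The $L^2$ norms of the maximal functions of the blocks are summable. Hence, for almost every $x$, the dyadic partial sums converge uniformly in $t$. Their limit is continuous in $t$, and for almost every $x$ its value at $t=0$ is $f(x)$.
\end{proof}

\section{Heuristics}

Nothing in this section is used in the proofs. Its purpose is to explain where $2/7$ comes from and what separates the argument from $1/4$.

Suppose that $|u|^2$ is about $\sqrt{NH}$ at $N$ points and that all pairs are edges with denominators near $N/H$. Lemma~\ref{divisor} allows at most $N/H$ times, so in the simplest case each time carries $H$ points. If these form a progression, only $N/H^3$ denominators are available at a given time. The common neighbors of two times are then described by pairs of denominators subject to \eqref{tri}, a condition of probability $H^{-2}$. Reaching all the times requires
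\[
\frac NH\le\Big(\frac N{H^3}\Big)^2\frac1{H^2},\qquad\text{that is,}\qquad H\le N^{1/7}.
\]
This corresponds to $|u|\le N^{2/7}$. The right side is the expected number of pairs, so a better error term in that count would not help.

The phases add a new constraint. The Gauss sums in \eqref{coherent} can add up without cancellation only if many frequencies solve \eqref{res}, and these frequencies fill progressions in $\Z^2$ that miss the origin. Such progressions consist mainly of nearly primitive vectors, to which Lemma~\ref{primitive} applies. For exact progressions this gains a fixed power of $H$. Our $\kappa$ is much smaller because the progressions are located only up to factors $N^{O(\delta)}$.

There is also an obstacle of principle. For smaller $H$ the counting no longer yields \eqref{proper}, and if the denominators themselves have large content, all the solutions of \eqref{res} may have large content too. We do not know how to exclude this possibility.

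\end{document}
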